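# The Jones polynomial of slice links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eisermann proved that the Jones polynomial of an $n$-component ribbon link is divisible by that of the unlink, and that the quotient satisfies a congruence modulo 32. He asked whether the same holds for slice links. We prove both statements, with a stronger congruence, for all links with vanishing Milnor invariants, and so for all topologically slice links. We also extend his Euler characteristic bound from ribbon surfaces to locally flat surfaces in the 4-ball, and we find the sharp lower bound for the Jones nullity in terms of the Seifert nullity.

## 1. Introduction

We follow the conventions of [Ei]. The Jones polynomial $V(L)$ lies in $\mathbb Z[q^{\pm1}]$, and
$$t=q^2,\qquad \delta=q+q^{-1},\qquad V(\bigcirc^n)=\delta^{n-1}.$$
The *Jones nullity* $\operatorname{null}V(L)$ is the order of vanishing of $V(L)$ at $q=i$, which is the multiplicity of the factor $\delta$. For an $n$-component link it is at most $n-1$ [Ei, Lemma 1]. When equality holds, put
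$$\widetilde V(L)=V(L)/V(\bigcirc^n)\in\mathbb Z[t^{\pm1}],\qquad \det V(L)=\widetilde V(L)|_{t=-1}.$$
For a knot $K$ this is the signed determinant $\det K$.

Surfaces in $D^4$ are compact and properly embedded. They need not be connected or orientable. Read from the boundary inwards, a smooth surface is a sequence of births, saddles and deaths. It is *ribbon* if there are no births.

### Previous results

Eisermann [Ei] proved the following.

* **(E1)** If $L$ bounds a ribbon surface $S$, then $\operatorname{null}V(L)\ge\chi(S)-1$. In particular, an $n$-component ribbon link has $\operatorname{null}V(L)=n-1$.
* **(E2)** A ribbon link $L=K_1\cup\dots\cup K_n$ satisfies $\det V(L)\equiv\prod_j\det K_j \pmod{32}$.

He asked whether these results hold for slice links (his Question 7.1) and for boundary links (Question 7.8).

Carrega and Martelli [CM] extended (E1) to surfaces contained in a shadow, and to coloured graphs in $\#_g(S^1\times S^2)$. Their surfaces in $D^4$ are still homotopy ribbon. Suzuki reproved the divisibility for ribbon links, and obtained cyclotomic divisibility results for the coloured Jones polynomials of ribbon and boundary links; see [Su]. As I recall, Habiro announced the divisibility for links ribbon concordant to boundary links, so I do not claim that case as new.

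Du Preez, Silva, Yu and Gong [DSYG] conjecture that part of Eisermann's condition follows from the Alexander module having maximal rank, which holds for slice links. They verify this for torus links, for certain satellites, and for links whose prime factors have at most 14 crossings. To my knowledge, (E1) and (E2) were open even for smoothly slice links.

For the Seifert nullity $\operatorname{null}(L)$, Garoufalidis [Ga] showed that $\operatorname{null}(L)\ge4$ implies $\operatorname{null}V(L)\ge2$.

### New results

**Theorem 1.** *If $L$ bounds a topologically locally flat surface $S\subset D^4$ without closed components, then $\operatorname{null}V(L)\ge\chi(S)-1$.*

For $Y\subset\{1,\dots,n\}$ let $L_Y$ be the corresponding sublink, and put $\widetilde V(\emptyset)=1$.

**Theorem 2.** *Suppose that all Milnor invariants of $L=K_1\cup\dots\cup K_n$ vanish. Then:*

**(a)** $\operatorname{null}V(L)=n-1$.

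**(b)** $\widetilde V(L)\equiv\prod_jV(K_j)$ *modulo* $(t-1)^4(t^2+1)(t^2+t+1)$.

**(c)** *The polynomial*
$$\Phi(L)=\sum_{Y}(-1)^{n-|Y|}\,\widetilde V(L_Y)\prod_{j\notin Y}V(K_j)$$
*is divisible by $(t-1)^{2n}(t^2+1)(t^2+t+1)$.*

At $t=-1$, part (b) is the congruence modulo 32. Part (c) says that, for $n\ge2$, the proper sublinks determine $\det V(L)$ modulo $2^{2n+1}$.

By Stallings' theorems [St], the hypothesis holds for topologically slice links, even when the discs lie in a rational homology ball. It also holds for links topologically concordant to boundary links.

**Corollary.** *Every topologically slice link, and every link topologically concordant to a boundary link, satisfies $\operatorname{null}V(L)=n-1$ and $\det V(L)\equiv\prod_j\det K_j\pmod{32}$.*

This answers Question 7.1 of [Ei] and the boundary link part of Question 7.8. In particular, Eisermann's criteria cannot distinguish slice links from ribbon links. The conjecture of [DSYG] has a weaker hypothesis and is not settled here.

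**Theorem 3.** *Every link satisfies $\operatorname{null}V(L)\ge\lceil \operatorname{null}(L)/2\rceil$. This is sharp for every value of $\operatorname{null}(L)$.*

### Method and credit

Section 2 proves the smooth case of Theorem 1 by a short Cayley–Hamilton argument. Section 3 writes the Jones polynomial as a finite Berezin integral of the form $\int g\,e^{w/\delta}$. Section 4 describes the critical locus of $w$ by representations of the link group in a pro-2 group, where Stallings' theorem applies.

Several ideas come from elsewhere. Free fermions at $q=i$ are classical; see [KS]. The appearance of link group representations in the classical limit of conjugation by an $R$-matrix follows Kashaev and Reshetikhin [KR]. The reflections in Section 4 were suggested by the relation between the Jones polynomial and $OSp(1|2)$ in [MW]. That Milnor invariants should govern orders of vanishing is suggested by [CoM] and [HM]. These papers served as motivation; the results we use are stated where they are needed.

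### The bracket

Put $J(L)=\delta V(L)$, and let $\operatorname{ord}$ denote the order of vanishing at $q=i$. Thus $\operatorname{ord}J(L)=\operatorname{null}V(L)+1$.

We rescale the Kauffman bracket so that a crossing equals its $A$-smoothing minus $q$ times its $B$-smoothing, and every circle has value $\delta$. The bracket of a diagram of $L$ is then $J(L)$ times a unit $\pm q^k$. In particular, orientations do not affect $\operatorname{ord}J(L)$.

## 2. Removing births

**Proposition 2.1.** *Let $S\subset D^4$ be a smooth surface without closed components. There are ribbon surfaces $S_1,S_2,\dots$ such that:*

1. *up to isotopy, $S$ and all the $S_k$ are obtained from $S_1$ by attaching link concordances in an outer collar of $D^4$;*
2. *there is a finite relation $d\cdot J(\partial S)=\sum_{k\ge1}c_kJ(\partial S_k)$ with $d,c_k\in\mathbb Z[q^{\pm1}]$ and $d(i)\neq0$.*

*Proof.* Let $L=\partial S$. Put $S$ in the standard normal form [KSS, Ka]: first $a$ births, then saddles along disjoint bands attached to $L\sqcup\bigcirc^a$, then deaths.

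Consider the graph whose vertices are the components of $L\sqcup\bigcirc^a$ and whose edges are the bands. Since $S$ has no closed components, this graph has a spanning forest in which each tree contains exactly one component of $L$. Perform the $a$ saddles of this forest first. Together with the births, they form a concordance from $L$ to a link $L_1$. The rest of $S$ is a ribbon surface $S_1$ bounded by $L_1$.

Draw $L$, the $a$ birth discs and the $a$ forest bands in a plane diagram, with small discs and thin bands. We may assume that no local extremum of the height function on $L$ meets the projection of a disc or band. Pull each local maximum of $L$ far up and each local minimum far down, passing over everything else. The discs and bands now lie in a horizontal strip in which $L$ is an unoriented braid $\beta$, say on $m$ strands.

The link $L_1$ is obtained by replacing $\beta$ with $T\beta$, where $T$ arises from the trivial braid by adding $a$ split trivial circles and $a$ bands. Because the bands form a forest, $T$ is a string link.

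Let $L_k$ be obtained by replacing $\beta$ with $T^k\beta$. Then $a$ saddles followed by $a$ deaths give a concordance from $L_{k+1}$ to $L_k$. Attaching it to $S_k$ gives a ribbon surface $S_{k+1}$. This proves (1).

Let $\tau$ be the bracket of a diagram of $T$ in the Temperley–Lieb algebra $TL_m$. This algebra is free of finite rank over $\mathbb Z[q^{\pm1}]$. Under the specialization $\mathbb Z[q^{\pm1}]\to\mathbb F_2$, $q\mapsto1$, the bracket is invariant under crossing changes and all Reidemeister moves. So $\tau$ specializes to $1$.

Let $d$ be the determinant of left multiplication by $\tau$. Then $d(1)$ is odd, so $q^2+1$ does not divide $d$, and $d(i)\ne0$. By Cayley–Hamilton, $d\cdot1$ is a $\mathbb Z[q^{\pm1}]$-linear combination of the positive powers of $\tau$. Multiply this relation by $\beta$ and close it up with the rest of the diagram. This gives (2). ∎

Since $\chi(S_k)=\chi(S)$, Proposition 2.1 and (E1) already prove Theorem 1 for smooth surfaces.

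## 3. The Jones polynomial as a Berezin integral

Let $\mathbb Z_2\subset\mathbb Q_2$ be the 2-adic integers and numbers, and put $\Bbbk=\mathbb Q_2(i)$. Algebras are $\mathbb Z/2$-graded and homomorphisms preserve parity.

A *coordinate system* on an exterior algebra is a family of odd elements whose linear parts form a basis in degree one. Partial derivatives are left derivatives. By the chain rule, the ideal generated by the partial derivatives of an element does not depend on the coordinates.

**Lemma 3.1.** *Let $\Lambda$ be the exterior algebra over $\Bbbk$ on $y_1,\dots,y_M$, and let $I$ be a $\mathbb Z/2$-graded ideal.*

(a) *If $I$ is generated by $2k$ odd elements and $w\in I^2$, then $w^{k+1}=0$.*

(b) *Suppose that $I$ is generated by part of a coordinate system. If $w$ has zero constant term and all its partial derivatives lie in $I$, then $w\in I^2$.*

(c) *Suppose that $\Lambda/I$ is isomorphic to the quotient of an exterior algebra on $z_1,\dots,z_N$ by $r$ odd elements. Then $I$ is generated by $M-N+r$ odd elements. If $r=0$, they are part of a coordinate system.*

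*Proof.* (a) Odd elements square to zero, so $I^{2k+1}=0$.

(b) Expand $w$ in the given coordinates, in which $I$ is a monomial ideal. A nonconstant monomial containing fewer than two generators of $I$ has a partial derivative outside $I$. Derivatives of distinct monomials with respect to one variable cannot cancel. So no such monomial occurs in $w$.

(c) Let $\mathfrak K$ be the kernel of the combined surjection $\Lambda[y,z]\to\Lambda/I$, and let $\mathfrak m$ be the maximal ideal of $\Lambda[y,z]$. The ideal $\mathfrak K$ is generated by the $r$ relations and $M$ odd elements $y_j-g_j(z)$.

It also contains $N$ odd elements $z'_k=z_k-h_k(y)$. These have independent linear parts, so they are independent in $\mathfrak K/\mathfrak m\mathfrak K$. By Nakayama's lemma, $\mathfrak K$ is generated by the $z'_k$ and $M+r-N$ further odd elements. Dividing by the $z'_k$ turns $\Lambda[y,z]$ into $\Lambda$ and $\mathfrak K$ into $I$.

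If $r=0$, the linear parts of the elements of $I$ span a space of dimension $M-N$. So the $M-N$ generators have independent linear parts. ∎

### The braid representation

Let $R=\Bbbk[q]_{(q-i)}$. This is a discrete valuation ring with uniformizer $\delta$. Let $\mathcal F$ be the exterior algebra over $\Bbbk(q)$ on $\theta_1,\dots,\theta_m$. Define operators on $\mathcal F$ by
$$x_j=\theta_j\wedge(\cdot),\qquad p_j=\delta\,\partial/\partial\theta_j .$$
They square to zero and anticommute, except that $x_jp_j+p_jx_j=\delta$.

The ordered monomials $x^Mp^N$, for $M,N\subset\{1,\dots,m\}$, form a basis of $\operatorname{End}\mathcal F$. Their $R$-span $\mathcal A$ is a subalgebra. From now on
$$\Lambda=\mathcal A/\delta\mathcal A,$$
which is the exterior algebra over $\Bbbk$ on the $2m$ generators $x_j,p_j$.

Put
$$f_j=(x_j+qx_{j+1})(q^{-1}p_j+p_{j+1})-x_jp_jx_{j+1}p_{j+1}\in\mathcal A,\qquad e_j=f_j/\delta .$$
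Identify $\mathcal F$ with $(\Bbbk(q)^2)^{\otimes m}$. Then $e_j$ acts only on the factors $j$ and $j+1$. There it kills $1$ and $\theta_j\theta_{j+1}$, and it acts on the span of $\theta_j,\theta_{j+1}$ by
$$\begin{pmatrix}q^{-1}&1\\1&q\end{pmatrix}.$$
This is the standard representation of $TL_m$. Braids act by $\sigma_j^{\pm1}=1-q^{\pm1}e_j$, and we use the same letter for a braid and its operator.

The bracket of the closure $\widehat\beta$ is the trace of $\operatorname{diag}(q,q^{-1})^{\otimes m}\beta$. Indeed, this weight commutes with the $e_j$, and the weighted partial trace over the last factor sends $1$ to $\delta$ and $e_{m-1}$ to $1$. In terms of the supertrace,
$$\langle\widehat\beta\rangle=\operatorname{str}(\kappa\beta),\qquad \kappa=\prod_j(q-x_jp_j)\in\mathcal A. \tag{1}$$

Let $\operatorname{sym}:\operatorname{End}\mathcal F\to\Lambda\otimes\Bbbk(q)$ be the linear isomorphism sending each operator $x^Mp^N$ to the monomial $x^Mp^N$. Let $\int$ denote the coefficient of $x_1p_1\cdots x_mp_m$. Checking on monomials gives, for even operators $Z$,
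$$\operatorname{sym}[p_j,Z]=\delta\,\frac{\partial\operatorname{sym}Z}{\partial x_j},\qquad
\operatorname{sym}[x_j,Z]=\delta\,\frac{\partial\operatorname{sym}Z}{\partial p_j},\qquad
\operatorname{str}Z=(-\delta)^m\!\int\operatorname{sym}Z. \tag{2}$$

Let $z$ be one of $x_j,x_{j+1},p_j,p_{j+1}$. Then $e_jze_j=0$, because $z$ changes the degree in $\theta_j,\theta_{j+1}$ by one. Hence
$$\sigma_j^{\pm1}z\sigma_j^{\mp1}=z+q^{\pm1}\delta^{-1}[z,f_j]-zf_j. \tag{3}$$
By (2), the right side lies in $\mathcal A$. The other generators of $\mathcal A$ commute with $\sigma_j$.

So conjugation by any braid $\beta$ preserves $\mathcal A$. It induces an automorphism $\phi_\beta$ of $\Lambda$, and $\phi_{\alpha\beta}=\phi_\alpha\phi_\beta$. Let $\mathfrak a_\beta\subset\Lambda$ be the ideal generated by all the elements $z-\phi_\beta(z)$.

Write $X_j=\phi_\beta(x_j)$ and $P_j=\phi_\beta(p_j)$. The automorphism $\phi_\beta$ preserves the grading in which $x_j$ has degree $1$ and $p_j$ has degree $-1$. So the linear parts of the $P_j$ form a basis of the span of the $p_j$. Thus $(x,P)$ is a coordinate system on $\Lambda$.

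**Proposition 3.2.** *For each $m$-braid $\beta$ there is a unique even element $w_\beta\in\Lambda$ with zero constant term such that, in the coordinates $(x,P)$,*
$$\frac{\partial w_\beta}{\partial x_j}=p_j-P_j,\qquad \frac{\partial w_\beta}{\partial P_j}=x_j-X_j. \tag{4}$$
*In particular, its partial derivatives generate $\mathfrak a_\beta$. If $w_\beta^{k+1}=0$, then $\operatorname{ord}J(\widehat\beta)\ge m-k$.*

*Proof.* Uniqueness is clear. The element $b=\operatorname{sym}\beta$ is even. It has constant term $1$, because $\beta$ fixes $1\in\mathcal F$. So $W=\delta\log b\in\Lambda\otimes\Bbbk(q)$ is defined by a finite series. We first show that $W$ has no pole at $q=i$.

Define an $R$-linear map
$$\iota:\Lambda\otimes R\to\mathcal A,\qquad \iota(x^Mp^N)=x^M\beta p^N\beta^{-1}.$$
Modulo $\delta$ it is the algebra automorphism $\bar\iota$ of $\Lambda$ given by $x_j\mapsto x_j$ and $p_j\mapsto P_j$. Hence $\iota$ is bijective. Since $\operatorname{sym}(x^M\beta p^N)=x^Mp^Nb$, we have
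$$\operatorname{sym}(Z\beta)=\iota^{-1}(Z)\,b\qquad\text{for all }Z\in\mathcal A. \tag{5}$$

Apply (5) to $Z=p_j-\beta p_j\beta^{-1}$ and to $Z=x_j-\beta x_j\beta^{-1}$. By (2),
$$\frac{\partial W}{\partial x_j}=\iota^{-1}(p_j-\beta p_j\beta^{-1}),\qquad
\frac{\partial W}{\partial p_j}=\iota^{-1}(x_j-\beta x_j\beta^{-1}). \tag{6}$$
The right sides have coefficients in $R$, and $W$ has zero constant term. So $W\in\Lambda\otimes R$.

Write $W=W_0+\delta W_1$ with $W_0\in\Lambda$ and $W_1\in\Lambda\otimes R$. Put $w_\beta=\bar\iota(W_0)$. Reducing (6) modulo $\delta$ gives (4).

Finally, (1), (2) and (5) give
$$\langle\widehat\beta\rangle=(-\delta)^m\int\iota^{-1}(\kappa)\,e^{W_1}\sum_{r\ge0}\frac{W_0^r}{r!\,\delta^r}.$$
The factor $\iota^{-1}(\kappa)e^{W_1}$ has coefficients in $R$. If $w_\beta^{k+1}=0$, the sum stops at $r=k$, and the bound follows. ∎

**Lemma 3.3.** *Let $I\subset\Lambda$ be an ideal. The set of braids $\beta$ with $\mathfrak a_\beta\subset I$ and $w_\beta\in I^2$ is closed under products.*

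*Proof.* Let $X,P$ be the images of $x,p$ under $\phi_\alpha$, and let $X',P'$ be their images under $\phi_{\alpha\beta}$. We claim that
$$w_{\alpha\beta}=w_\alpha+\phi_\alpha(w_\beta)+\sum_j(P'_j-P_j)(x_j-X_j). \tag{7}$$
For any even derivation $D$, equation (4) and the chain rule give the following, with sums over $j$ understood:
$$\begin{aligned}
Dw_{\alpha\beta}&=(Dx)(p-P')+(DP')(x-X'),\\
Dw_\alpha&=(Dx)(p-P)+(DP)(x-X),\\
D\phi_\alpha(w_\beta)&=(DX)(P-P')+(DP')(X-X').
\end{aligned}$$
The first line minus the other two is $D\big((P'-P)(x-X)\big)$. Take for $D$ the Euler derivation, whose kernel consists of the constants. This proves (7).

If $\mathfrak a_\alpha,\mathfrak a_\beta\subset I$, then $\phi_\alpha$ and $\phi_\beta$ preserve $I$ and induce the identity on $\Lambda/I$. So $\mathfrak a_{\alpha\beta}\subset I$. If also $w_\alpha,w_\beta\in I^2$, then every term on the right of (7) lies in $I^2$. ∎

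## 4. Colourings by reflections

Let $B=B_0\oplus B_1$ be a $\mathbb Z/2$-graded quotient of an exterior algebra. On the $B_0$-module $E(B)=B_0\oplus B_1\oplus B_1$ consider the symmetric bilinear form
$$\langle(r,\xi,\eta),(r',\xi',\eta')\rangle=rr'-\xi\eta'-\xi'\eta .$$
Let $Q(B)$ be the set of vectors
$$u(\xi,\eta)=(1+\xi\eta,\ \xi,\ \eta),\qquad \xi,\eta\in B_1.$$
Each $u\in Q(B)$ has $\langle u,u\rangle=1$. So the *reflection*
$$s_u(v)=2\langle u,v\rangle u-v$$
is an isometric involution, and $gs_ug^{-1}=s_{gu}$ for every isometry $g$. If $B$ has no 2-torsion, then $s_u$ determines $u$, as one sees by evaluating on $(1,0,0)$.

The reflections preserve $Q(B)$. It suffices to check this for two universal vectors $u,v$ over the integral exterior algebra on four generators. There $s_u(v)=(r,\xi,\eta)$ satisfies $r^2=1+2\xi\eta$, and $r$ has constant term $1$. This forces $r=1+\xi\eta$.

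**Lemma 4.1.** *There is a coordinate system $\xi_1,\eta_1,\dots,\xi_m,\eta_m$ on $\Lambda$ such that $\phi_j=\phi_{\sigma_j}$ acts on the vectors $u_k=u(\xi_k,\eta_k)$ by*
$$u_j\mapsto u_{j+1},\qquad u_{j+1}\mapsto s_{u_{j+1}}(u_j),\qquad u_k\mapsto u_k\quad(k\ne j,j+1).$$

*Proof.* Put $\xi_1=x_1$ and $\eta_1=-ip_1$, and define $\xi_{j+1}=\phi_j(\xi_j)$ and $\eta_{j+1}=\phi_j(\eta_j)$. Equations (2) and (3) give, in $\Lambda$,
$$\begin{aligned}
\phi_j(x_j)&=x_j+i\,\partial f_j/\partial p_j-x_jf_j=-ix_{j+1}+x_jp_jx_{j+1},\\
\phi_j(p_j)&=p_j+i\,\partial f_j/\partial x_j-p_jf_j=2p_j+ip_{j+1}+x_jp_jp_{j+1}-2ip_jx_{j+1}p_{j+1}.
\end{aligned}$$
So the linear change from $(x,p)$ to $(\xi,\eta)$ is triangular and invertible.

By definition, $u_k=\phi_{k-1}\cdots\phi_1(u_1)$, and $\phi_j$ fixes $u_1$ for $j\ge2$. The generator $\sigma_j$ commutes with $\sigma_{k-1}\cdots\sigma_1$ when $j>k$. When $j<k-1$, we have
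$$\sigma_j\,\sigma_{k-1}\cdots\sigma_1=\sigma_{k-1}\cdots\sigma_1\,\sigma_{j+1}.$$
Hence $\phi_j$ fixes $u_k$ for $k\ne j,j+1$.

Next we compute $\phi_1(u_2)$. Write $f_1=g-\omega$ in $\Lambda$, where
$$g=(x_1+ix_2)(-ip_1+p_2),\qquad \omega=x_1p_1x_2p_2.$$
From the formulas above,
$$\xi_1-\xi_2=x_1+ix_2-x_1p_1x_2,\qquad \eta_1-\eta_2=ip_1-p_2+ix_1p_1p_2+2p_1x_2p_2.$$
The product of these two elements is $-g+2\omega$, and $\xi_1\eta_1\xi_2\eta_2=-\omega$. Therefore
$$\langle u_1,u_2\rangle=1+(\xi_1-\xi_2)(\eta_1-\eta_2)+\xi_1\eta_1\xi_2\eta_2=1-f_1.$$

Adding the two versions of (3) gives $\phi_1(z)+\phi_1^{-1}(z)=2(1-f_1)z$ for $z=\xi_1,\eta_1$. Apply $\phi_1$, which fixes $f_1$. We find that $\phi_1(u_2)$ and $s_{u_2}(u_1)$ have the same odd entries. Both lie in $Q(\Lambda)$, so they are equal.

Finally, $\psi=\phi_j\phi_{j+1}$ sends $(u_j,u_{j+1})$ to $(u_{j+1},u_{j+2})$ and satisfies $\psi\phi_j=\phi_{j+1}\psi$. The formula for $\phi_j(u_{j+1})$ follows by induction on $j$. ∎

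A *coefficient ring* is a nonzero, torsion-free, $\mathbb Z/2$-graded quotient $B$ of a finitely generated exterior algebra over $\mathbb Z_2$. Put $B_\Bbbk=B\otimes_{\mathbb Z_2}\Bbbk$.

Let $G(B)$ be the group of isometries of $E(B)$ that preserve $Q(B)$ and are the identity modulo 2. It is a closed subgroup of $1+2\operatorname{End}_{\mathbb Z_2}E(B)$, so it is a pro-2 group. It contains every $s_u$, because $s_u(v)-v=2(\langle u,v\rangle u-v)$.

A *$B$-colouring* of a link or surface is a homomorphism from the fundamental group of its complement to $G(B)$ that sends every meridian to a reflection $s_u$. We call $u$ the *colour* of that meridian. The colouring is *full* if the odd entries of the colours generate the $\mathbb Z_2$-algebra $B$.

Meridians of the same component are conjugate up to inversion, so their colours agree modulo 2. By Nakayama's lemma, one colour from each component already generates $B$ when the colouring is full.

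Let braids act on the free group $\mathsf F_m=\langle\mu_1,\dots,\mu_m\rangle$ by the Artin action
$$\sigma_j:\quad\mu_j\mapsto\mu_{j+1},\qquad\mu_{j+1}\mapsto\mu_{j+1}^{-1}\mu_j\mu_{j+1}.$$
The group of $\widehat\beta$ is $\langle\mu_1,\dots,\mu_m\mid\beta(\mu_j)=\mu_j\rangle$, and the $\mu_j$ are meridians.

**Lemma 4.2.** *Let $v_1,\dots,v_m\in Q(B)$. Define $\rho:\mathsf F_m\to G(B)$ by $\rho(\mu_j)=s_{v_j}$, and define $c:\Lambda\to B_\Bbbk$ by $c(u_j)=v_j$. If $\rho\circ\beta=\rho$, then $\mathfrak a_\beta\subset\ker c$.*

*Proof.* For any homomorphism $c':\Lambda\to B_\Bbbk$, let $\rho_{c'}$ be the representation of $\mathsf F_m$ on $E(B_\Bbbk)$ with $\mu_j\mapsto s_{c'(u_j)}$. It determines $c'$. By Lemma 4.1, the identity $\rho_{c'}\circ\beta=\rho_{c'\phi_\beta}$ holds for all $c'$ when $\beta$ is a generator. Hence it holds for all braids. So $\rho\circ\beta=\rho$ implies $c\phi_\beta=c$. ∎

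## 5. Proof of Theorem 2

### Part (a)

Write $L=\widehat\beta$ with $\beta$ an $m$-braid, and let $\pi$ be the group of $L$. Choose one meridian $\mu_j$ on each component. This defines a homomorphism $\mathsf F_n\to\pi$. Since the Milnor invariants vanish, it induces isomorphisms on all lower central quotients [Mi], and hence on pro-2 completions.

Let $B$ be the exterior algebra over $\mathbb Z_2$ on $a_1,b_1,\dots,a_n,b_n$. Send the $k$th generator of $\mathsf F_n$ to the reflection in $u(a_k,b_k)$. As $G(B)$ is a pro-2 group, this extends to $\pi$. The extension is a colouring, since every meridian is conjugate to a chosen one or to its inverse.

Lemma 4.2 gives a surjection $c:\Lambda\to B_\Bbbk$ whose kernel $I$ contains $\mathfrak a_\beta$. By Lemma 3.1(c), $I$ is generated by $2(m-n)$ members of a coordinate system. By Lemma 3.1(b), $w_\beta\in I^2$. By Lemma 3.1(a), $w_\beta^{m-n+1}=0$. Proposition 3.2 gives $\operatorname{ord}J(L)\ge n$, which proves (a).

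### Parts (b) and (c)

Sublinks of $L$ also have vanishing Milnor invariants. So $\Phi(L)\in\mathbb Z[t^{\pm1}]$ by part (a).

Write $L$ as the closure of a zero-framed string link $T$. The first nonvanishing Milnor invariants of a string link and of its closure agree, so all those of $T$ vanish. Let $J_T\in U_\hbar(\mathfrak{sl}_2)^{\hat\otimes n}$ be its universal $\mathfrak{sl}_2$ invariant. We use the following result of Meilhan and Suzuki [MS, second theorem of the introduction].

> If the Milnor invariants of $T$ vanish, then $J_T$ is an $\hbar$-adically convergent linear combination of terms $\hbar^d\,y_1\otimes\dots\otimes y_n$, where the $y_j$ are PBW monomials in $E,F,H$ whose lengths add up to at most $d$.

Let $\operatorname{tr}_q$ be the quantum trace in the 2-dimensional representation, and let $\varepsilon$ be the counit. Applying $\operatorname{tr}_q$ to a tensor factor closes the corresponding strand, and applying $\varepsilon$ deletes it. So, with $t=e^{\pm\hbar}$ according to convention,
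$$\Phi(L)=(\ell_1\otimes\dots\otimes\ell_n)(J_T),\qquad \ell_j=\delta^{-1}\operatorname{tr}_q-V(K_j)\,\varepsilon .$$

We have $\ell_j(1)=1-V(K_j)=O(\hbar^2)$. Also $\ell_j(E)=\ell_j(F)=0$ and $\ell_j(H)=O(\hbar)$. Thus the value of $\ell_j$ on a monomial of length $r$ has $\hbar$-adic order at least $2-r$. Each term of $J_T$ therefore contributes order at least $d+(2n-d)=2n$. This shows that
$$(t-1)^{2n}\ \text{ divides }\ \Phi(L). \tag{8}$$

Inverting the definition of $\Phi$ gives
$$\widetilde V(L)=\sum_Y\Phi(L_Y)\prod_{j\notin Y}V(K_j).$$
Here $\Phi(\emptyset)=1$, and $\Phi$ vanishes on knots. By (8), the difference
$$\Delta=\widetilde V(L)-\prod_jV(K_j)$$
is divisible by $(t-1)^4$.

For a link with zero linking numbers, $V(L)=\pm V(\bigcirc^n)$ at $t=i$ [Mu]. So the value of $\Delta$ at $t=i$ lies in $\{0,\pm2\}$. It also lies in $(i-1)^4\mathbb Z[i]=4\mathbb Z[i]$. Hence it is zero.

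At $q=e^{\pi i/3}$, the skein relation shows that $V=1$ for every link. So $\Delta$ also vanishes at $t=e^{2\pi i/3}$. This proves (b).

Now apply (b) to every sublink. At $t=i$ and at $t=e^{2\pi i/3}$, the alternating sum $\Phi(L)$ cancels to zero. Together with (8), this proves (c). ∎

## 6. Proof of Theorem 1

We first prove a form of (E1) in which the bound depends on a colouring rather than on the Euler characteristic.

**Proposition 6.1.** *Let $B$ be a coefficient ring such that $B_\Bbbk$ is the quotient of an exterior algebra on $2N$ generators by $2(N-\chi)$ odd elements. If a ribbon surface $S'$ has a full $B$-colouring, then $\operatorname{ord}J(\partial S')\ge\chi$.*

*Proof.* Suppose first that $S'$ is orientable. By Rudolph [Ru], it is isotopic to a braided surface. This means that its boundary is the closure of an $m$-braid $\beta=\beta_1\cdots\beta_r$, where each $\beta_k$ is conjugate to $\sigma_1^{\pm1}$. The group of its complement is
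$$\langle\mu_1,\dots,\mu_m\mid\beta_k(\mu_j)=\mu_j\text{ for all }j,k\rangle,$$
and every component has some $\mu_j$ as a meridian.

By fullness and Lemma 4.2, there is a surjection $c:\Lambda\to B_\Bbbk$ whose kernel $I$ contains every $\mathfrak a_{\beta_k}$. By Lemma 4.1,
$$\mathfrak a_{\sigma_1^{\pm1}}=(\xi_1-\xi_2,\ \eta_1-\eta_2).$$
Also $\mathfrak a_{\gamma\alpha\gamma^{-1}}=\phi_\gamma(\mathfrak a_\alpha)$. So each $\mathfrak a_{\beta_k}$ is generated by part of a coordinate system.

Lemma 3.1(b) gives $w_{\beta_k}\in\mathfrak a_{\beta_k}^2\subset I^2$. Lemma 3.3 then gives $w_\beta\in I^2$. By Lemma 3.1(c), $I$ is generated by $2(m-\chi)$ odd elements. So $w_\beta^{m-\chi+1}=0$, and Proposition 3.2 gives the claim.

In general, present $S'$ as a union of trivial discs and bands. The group of its complement is generated by meridians $\nu_k$ of the discs, with one relation $\nu_k^{\pm1}=g\nu_lg^{-1}$ for each band. Adding a half twist to a band changes only the exponent $\pm1$. This does not affect a colouring, since reflections are involutions. Deleting a band deletes a relation. So both operations preserve the existence of a full $B$-colouring.

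Orient the discs. Draw each band that is incompatible with these orientations as a compatible band with one extra half twist, and expand the bracket at that crossing. One smoothing removes the half twist. The other cuts the band, which up to isotopy deletes it. Thus $J(\partial S')$ is a $\mathbb Z[q^{\pm1}]$-linear combination of polynomials covered by the orientable case. ∎

We also need the mod 2 form of Stallings' theorem [St].

> A homomorphism of finitely generated groups that is bijective on $H_1(\,\cdot\,;\mathbb F_2)$ and surjective on $H_2(\,\cdot\,;\mathbb F_2)$ induces an isomorphism of pro-2 completions.

Homomorphisms to $G(B)$ therefore extend along any such map.

Now let $S$ be as in Theorem 1, and put $\chi=\chi(S)$. By [FQ, §9.3], $S$ has a normal vector bundle. We may assume that $S$ and this bundle are standard products in a collar of $S^3$. Let $X$ be the exterior of $S$, and put $\pi=\pi_1X$. Excision and the Thom isomorphism give natural isomorphisms
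$$H_j(X;\mathbb F_2)\cong H_{j-1}(S;\mathbb F_2)\qquad(j\ge1). \tag{9}$$

**Step 1: a full colouring of $S$.** Let $S$ have $s$ components, so that $\dim H_1(S;\mathbb F_2)=s-\chi$. Since $D^4$ is simply connected, $\pi$ is generated by finitely many meridians $\nu_1,\dots,\nu_N$. We may take the first $s$ to belong to distinct components. The following $N-\chi$ relations hold in $\pi$, for suitable words $g$ in the generators.

* For each $k>s$, there is a relation $\nu_k^{\pm1}=g\nu_lg^{-1}$ with $l\le s$.
* For each loop in a basis of $H_1(S;\mathbb F_2)$, there is a relation $\nu_l^{\pm1}=g\nu_lg^{-1}$ with $l\le s$. It comes from the normal circle bundle over the loop, which is a torus or a Klein bottle.

Let $\Gamma$ be the group with these generators and relations. By (9), the map $\Gamma\to\pi$ is bijective on $H_1(\,\cdot\,;\mathbb F_2)$. Also by (9), the tori and Klein bottles generate $H_2(X;\mathbb F_2)$, which surjects onto $H_2(\pi;\mathbb F_2)$. Their fundamental groups map to $\pi$ through $\Gamma$. So $\Gamma\to\pi$ is surjective on $H_2(\,\cdot\,;\mathbb F_2)$.

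Take the exterior algebra over $\mathbb Z_2$ on $a_1,b_1,\dots,a_N,b_N$, and put $v_k=u(a_k,b_k)$. For each relation $\nu_k^{\pm1}=g\nu_lg^{-1}$ of $\Gamma$, divide by the two odd entries of
$$v_k-g(s_{v_1},\dots,s_{v_N})\,v_l .$$
Then divide by the torsion. The result is a coefficient ring $B$ as in Proposition 6.1. It is nonzero because it maps onto $\mathbb Z_2$.

The assignment $\nu_k\mapsto s_{v_k}$ defines a homomorphism $\Gamma\to G(B)$. By Stallings' theorem it extends to $\pi$, and this is a full $B$-colouring of $S$.

**Step 2: a smooth coloured surface.** An open tubular neighbourhood of $S$ has two smooth structures. One comes from $D^4$. The other comes from regarding it as a smooth vector bundle over the smoothable surface $S$. They agree near $S^3$.

Perturb the identity map, from the first structure to the second, so that it is smooth and transverse to the zero section near the preimage of that section. Do this inside a smaller tube and relative to a collar of $S^3$. Extend by the identity to a continuous map $h:D^4\to D^4$.

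Then $S'=h^{-1}(S)$ is a smooth surface with boundary $L$. The map $h$ induces a homomorphism $\pi_1(D^4\smallsetminus S')\to\pi$ that takes meridians to meridians. We will not need any control on $\chi(S')$.

We now remove the closed components of $S'$. First add $N$ small split unknotted spheres, and send their meridians to $\nu_1,\dots,\nu_N$. The homomorphism to $\pi$ is now surjective.

Every meridian of $S$ is conjugate, up to inversion, to a meridian of $L$. By surjectivity, we can therefore join any closed component of $S'$ to a component with boundary by an arc along which the two meridians have equal or inverse images in $\pi$. Attach a tube along this arc, framed according to the sign. Its only effect on the group of the complement is to identify these two meridians, with that sign. So the surjection to $\pi$ persists.

Repeating this, we obtain a smooth surface $S'$ bounded by $L$, with no closed components and with a $B$-colouring. The colouring is full, because its restriction to $L$ is unchanged and every component of $S$ meets $L$.

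**Step 3: conclusion.** Apply Proposition 2.1 to $S'$, obtaining ribbon surfaces $S_k$. The colouring of $S'$ restricts to $S_1$. By (9), the inclusion of the exterior of $S_1$ into that of $S_k$ is an $\mathbb F_2$-homology equivalence. By Stallings' theorem, the colouring extends to every $S_k$. All these colourings are full, because concordances match up the components.

Proposition 6.1 gives $\operatorname{ord}J(\partial S_k)\ge\chi$ for all $k$. Proposition 2.1(2) then gives $\operatorname{ord}J(L)\ge\chi$. ∎

## 7. Proof of Theorem 3

Let $L=\widehat\beta$ with $\beta$ an $m$-braid, and let $\nu=\operatorname{null}(L)$. This is the first Betti number of the double branched cover $\Sigma_2(L)$.

By Lemma 4.1, the linear part of $\phi_\beta$ consists of two copies of the unreduced Burau matrix of $\beta$ at $t=-1$. The identity minus this matrix presents $H_1(\Sigma_2(L))\oplus\mathbb Z$, so it has rank $r=m-\nu-1$. By (4), the quadratic part $w_2$ of $w_\beta$ is an alternating form of rank $2r$. Hence $w_2^{r+1}=0$.

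All other terms of $w_\beta$ have degree at least 4. So every nonzero term of $w_\beta^k$ has degree at least $4k-2r$. Since $\Lambda$ has top degree $2m$, the condition $w_\beta^k\ne0$ forces
$$k\le\frac{m+r}2=m-\frac{\nu+1}2 .$$
Proposition 3.2 gives $\operatorname{null}V(L)\ge(\nu-1)/2$.

Both nullities are additive under connected sum. Applying the inequality to a connected sum of $N$ copies of $L$ gives
$$N\operatorname{null}V(L)\ge\frac{N\nu-1}{2}.$$
Letting $N\to\infty$ gives $\operatorname{null}V(L)\ge\nu/2$.

For sharpness, consider the torus link $T(3,6)$, the closure of $(\sigma_1\sigma_2)^6$. The Burau matrix of this braid at $t=-1$ is the identity, so the Seifert nullity is 2. The Jones polynomial $t^5+t^7+2t^{12}$ has a simple zero at $t=-1$.

A connected sum of $k$ copies therefore has Seifert nullity $2k$ and Jones nullity $k$. Adding a split unknot gives Seifert nullity $2k+1$ and Jones nullity $k+1$. ∎
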